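\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\hp}{\mathsf p}
\renewcommand{\hat}{\widehat}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

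\title[Tracy--Widom limit of sticky Brownian motion]{Tracy--Widom limit of sticky Brownian motion\\ beyond the KPZ equation scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the quenched probability that a particle in a Howitt--Warren flow has moved a distance $x$ at time $t$. Das, Drillick and Parekh showed that its logarithm converges to the KPZ equation when $x\asymp t^{3/4}$, and conjectured Tracy--Widom fluctuations for larger $x$. We prove the Tracy--Widom limit for every flow when $t^{3/4}\ll x\ll t^{15/17}$, with a centering and scaling that depend only on the total mass of the characteristic measure. For each characteristic measure we find the sharp exponent up to which this statement holds. It is $15/17$ for generic measures and at least $12/13$ for symmetric ones, and for the uniform measure the statement holds whenever $t^{3/4}\ll x\ll t$. As a corollary, the maximum of $N$ sticky Brownian motions has Tracy--Widom fluctuations at times $(\log N)^{17/13}\ll t\ll(\log N)^2$.
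\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}
For a diffusion in a time-dependent random medium on the line, the fluctuations of the quenched law depend on how far into the tail one looks. The physics papers \cite{LDT17,BLD20} predicted that they change character at distance $x\asymp t^{3/4}$, where the KPZ equation appears. Das, Drillick and Parekh \cite{DDP23} proved this for all Howitt--Warren flows, with a limit that depends on the flow only through the total mass of its characteristic measure. Other environments were treated in \cite{DDP24,Par24}. Below the critical scale the fluctuations are Gaussian \cite{Yu16,DP25}.

Above the critical scale, the conjecture in \cite[Figure 1]{DDP23} is that the fluctuations are Tracy--Widom. Here much less is known; see the recent account in \cite[Section 1.1]{DPS26}. Tracy--Widom limits have been proved for exactly solvable environments at sufficiently large velocities $x/t$: for the beta random walk in \cite{BC17,OPR21}, and for the flow with uniform characteristic measure in \cite{BR20}. For static planar environments, directions close to a coordinate axis are treated in \cite{GRSZ26}. The result closest to ours concerns a different model. Building on Krishnan and Quastel \cite{KQ18}, Ransford \cite{Ran23} proved a Tracy--Widom limit for directed polymers with general weights at inverse temperature $n^{-\alpha}$, $1/5<\alpha<1/4$, and conjectured that it holds for $\alpha>2/17$.

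In this paper we prove the Tracy--Widom limit for all Howitt--Warren flows in a polynomial window above $t^{3/4}$. The velocity $x/t$ plays the role of the inverse temperature, and we reach $x/t\ll t^{-2/17}$. We also show that the dependence on the total mass alone, discovered in \cite{DDP23}, breaks down at exactly this point.

\subsection{The model: Sticky Brownian motion}
Let $\nu$ be a finite nonzero measure on $[0,1]$. The Howitt--Warren flow with characteristic measure $\nu$ is a family of random probability kernels $K_{s,t}(a,\dd z)$ on $\R$. The kernels satisfy the Chapman--Kolmogorov equation and are independent over disjoint time intervals. Under the annealed law, $n$ particles sampled from them form the driftless $n$-point sticky Brownian motion of \cite{HW09}. We use the normalization of \cite{SSS14} and \cite[Definition 1.2]{DDP23}. In particular each particle is a standard Brownian motion, and for two particles $X,X'$ with $V_t:=\int_0^t\ind_{\{X_s=X'_s\}}\dd s$,
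\begin{equation}\label{pair}
\langle X,X'\rangle_t=V_t,\qquad |X_t-X_t'|-4\nu([0,1])V_t\ \text{ is a martingale}.
\end{equation}
We put
\[
Y^\nu(t,x):=K_{0,t}(0,[x,\infty)),\qquad \sigma:=\frac1{2\nu([0,1])}.
\]
Brownian scaling \cite[Proposition 2.4]{SSS14} gives
\begin{equation}\label{scaling}
Y^\nu(t,x)\stackrel d= Y^{r\nu}(t/r^2,x/r),\qquad r>0 .
\end{equation}

\subsection{Main results}
Let $\psi$ be the digamma function and $J(v):=\max_{\theta>0}\{v\psi'(\theta)+\frac12\psi''(\theta)\}$. This function appears in \cite{BR20}. By Stirling's series, as $v\downarrow0$ the maximizer satisfies $\theta\sim1/v$, and
\begin{equation}\label{Jexp}
J(v)=\frac{v^2}2+\frac{v^4}{24}-\frac{v^6}{80}+O(v^8),\qquad J'(v)=v+\frac{v^3}6+O(v^5).
\end{equation}
Define the centered logarithm of the tail by
\[
\cN^\nu(t,x):=\log Y^\nu(t,x)+\frac t{\sigma^2}J\Big(\frac{\sigma x}t\Big)+\log\frac tx\ \in[-\infty,\infty).
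\]
Let $\fu$ be the multiple of Lebesgue measure on $[0,1]$ with the same mass as $\nu$. Set
\[
m=m(\nu):=\inf\Big\{j\ge1:\int q^j\,\dd\nu\ne\int q^j\,\dd\fu\Big\},\qquad \beta(\nu):=1-\frac2{9m+8}.
\]
Thus $\beta(\nu)\ge15/17$ always, $\beta(\nu)\ge12/13$ if $\nu$ is symmetric about $1/2$, and $\beta(\nu)=1$ exactly when $\nu=\fu$. We write $\chi$ for a GUE Tracy--Widom random variable.

\begin{thm}[Tracy--Widom limit and its range]\label{main}
Let $\nu$ be any finite nonzero measure on $[0,1]$, and let $x=x(t)$ with $t\to\infty$.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item If $t^{3/4}\ll x\ll t^{\beta(\nu)}$, then
\[
\Big(\frac{\sigma^2x^4}{2t^3}\Big)^{-1/3}\cN^\nu(t,x)\stackrel d\to\chi .
\]
\item Suppose $m<\infty$ and $t^{\beta(\nu)}\ll x\le t^{1-\delta}$ for some $\delta>0$. Let $S:=t(x/t)^{3m+4}$, and let $\iota$ be the sign of $(-1)^m\int q^m\,\dd(\nu-\fu)$. Then
\[
\lim_{\gamma\downarrow0}\liminf_{t\to\infty}\Pr\big(\gamma S\le \iota\,\cN^\nu(t,x)\le S/\gamma\big)=1 .
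\]
Since $S\gg(x^4/t^3)^{1/3}$, the left side in (a) tends to $\iota\cdot\infty$ in probability.
\end{enumerate}
\end{thm}

In particular, for every flow and $t^{3/4}\ll x\ll t^{15/17}$,
\[
\log K_{0,t}(0,[x,\infty))=-\frac{x^2}{2t}-\frac{\sigma^2x^4}{24t^3}+\frac{\sigma^4x^6}{80t^5}-\log\frac tx+\Big(\frac{\sigma^2x^4}{2t^3}\Big)^{1/3}\chi_t,\qquad \chi_t\stackrel d\to\chi .
\]
The main input is a quantitative comparison between flows.

\begin{thm}[Comparison]\label{comp}
Let $m\ge1$ and $\delta\in(0,\frac14)$. Let $\nu,\nu'$ be finite nonzero measures on $[0,1]$ with the same moments of orders $0,\dots,m-1$. There is $C$ such that for $t\ge C$, $t^{-1/4}\le\la\le t^{-\delta}$, $x\le\la t$ and $f\in C_b^{m+3}(\R)$,
\[
\big|\Ex f(\log Y^\nu(t,x))-\Ex f(\log Y^{\nu'}(t,x))\big|\le C\max_{1\le j\le m+3}\|f^{(j)}\|_\infty\big(\la^{3m+4}t+\la^{m+2}\log t\big)+\frac{C\|f\|_\infty}t .
\]
Here $f(-\infty)$ may be any number of modulus at most $\|f\|_\infty$.
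\end{thm}

\begin{rk}
We comment on the scope of these results.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item For the uniform measure, Theorem \ref{main} proves the conjecture of \cite{DDP23} in the whole range $t^{3/4}\ll x\ll t$. For other measures we do not obtain the whole range. Part (b) shows that our centering is wrong beyond $t^{\beta(\nu)}$. A Tracy--Widom limit should still hold there with a centering that depends on all of $\nu$, and this remains open. Our results concern one-point laws only.
\item In the regime $x\asymp t^{3/4}$ of \cite{DDP23}, Theorem \ref{comp} adds a rate. For any two flows with the same total mass, the expectations of a smooth function of the logarithm of the tail differ by $O(t^{-3/4}\log t)$.
\item Apply Theorem \ref{comp} with $\nu'=\fu$ and test functions varying on the scale $x^4/t^3$. Together with Theorem \ref{main} for $\fu$, this shows that for every $\nu$ and $t^{3/4}\ll x\le t^{1-\delta}$,
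\[
\frac{t^3}{x^4}\Big(\log Y^\nu(t,x)+\frac{x^2}{2t}+\log\frac tx\Big)\to-\frac{\sigma^2}{24}\quad\text{in probability}.
\]
The order $x^4/t^3$ of this correction is the one conjectured in \cite[Section 1.1]{DPS26}.
\end{enumerate}
\end{rk}

\subsubsection{Connection to extreme value theory}
The behavior of the largest of $N$ particles at times between $\log N$ and $(\log N)^2$ was left open in \cite[Section 1.3.1]{DDP23}. The next result covers the times $(\log N)^{17/13}\ll t\ll(\log N)^2$ for every $\nu$, and all the intermediate times for the uniform measure.

\begin{cor}\label{max}
Let $(X^1,\dots,X^N)$ be an $N$-point sticky Brownian motion started at $0$, and suppose $t^{1/2}\ll\log N\ll t^{2\beta(\nu)-1}$. Let $x_*\sim\sqrt{2t\log N}$ solve $\sigma^{-2}tJ(\sigma x_*/t)+\log(t/x_*)=\log N$. Then
\[
(\sigma^2x_*/2)^{-1/3}\Big(\max_{i\le N}X^i_t-x_*\Big)\stackrel d\to\chi .
\]
\end{cor}

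\subsection{Proof idea}

\subsubsection{Replacement}
Write $\la=x/t$. We replace $\nu$ by $\fu$ in one unit time interval after another. The use of Lindeberg's method in this setting comes from \cite{KQ18,Ran23}, and from \cite{Ran23} we also take the idea of conditioning on the environment outside a time window and controlling the slope across it. One replacement costs $\int(\Pi/Y)^{m+2}\dd y$. Here $\Pi(y)$ is the mass near $y$ of the flow started from $(0,0)$, multiplied by that of the dual flow started from $(t,x)$. One expects $\Pi/Y$ to be of size $\la^3$ on an interval of length $\la^{-2}$. The total cost is then $\la^{3m+4}t$, which is smaller than the fluctuations $(\la^4t)^{1/3}$ precisely when $x\ll t^{\beta(\nu)}$.

\subsubsection{Delocalization}
We have to prove this bound on $\Pi/Y$ without any loss, at times when the quenched and annealed tails are far apart. A chaining argument shows that the slope across every window longer than $\la^{-3}$ is $O(\la)$. We then use the longest window, up to length $\la^{-4}$, for which the tail is comparable to its conditional expectation. This avoids any need for negative moments. For part (b) of Theorem \ref{main} we compare $\nu$ with a uniform measure of slightly different mass. The leading replacement error then has a sign, up to a small remainder.

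\subsubsection{The uniform flow}
The Fredholm determinant of \cite{BR20} has a critical point at $\theta\sim t/x$. The analysis there needs $\theta<1$, whereas we need $\theta\to\infty$. A closed contour of width greater than one meets its own integer translates, and the kernel has poles at such pairs of points. We therefore deform only one part of the contour. The effect of the crossed poles on the Schur complement of the other part can be summed exactly, and it is negligible.

\subsection*{Organization}
Section \ref{sec2} contains estimates up to the time scale of the KPZ equation. Section \ref{sec3} proves the delocalization bound, and Section \ref{sec4} proves Theorem \ref{comp}. Section \ref{sec5} treats the uniform flow and can be read on its own. Theorem \ref{main} and Corollary \ref{max} are proved in Section \ref{sec6}.

\subsection*{Notation and conventions}
The letters $c,C$ denote positive constants whose values may vary. We write $\|\cdot\|_p$ for the $L^p(\Pr)$ norm, $\hp_\tau$ for the heat kernel, and $\Psi_\tau(d):=\int_d^\infty\hp_\tau$. We often use
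\begin{equation}\label{gauss}
\frac{c\,e^{-d_+^2/2\tau}}{1+d_+/\sqrt\tau}\le\Psi_\tau(d)\le e^{v^2\tau/2-vd},\qquad d\in\R,\ v\ge0 .
\end{equation}
A flow is \emph{admissible} if it is a concatenation of finitely many independent Howitt--Warren flows whose characteristic measures have masses in $[\frac14,1]$. All constants in Sections \ref{sec2} and \ref{sec3} are uniform over admissible flows.

\section{Sticky Brownian motion estimates}\label{sec2}

\subsection{Three properties of the flow}\label{sec21}
\emph{Martingales.} Let $h$ be a smooth solution of $\partial_sh+\frac12\partial_z^2h=0$ whose derivatives grow at most exponentially. Then
\begin{equation}\label{mart}
\int K_{0,s}(a,\dd z)h(s,z)\ \text{ is a martingale with bracket }\int_0^s\sum_zK_{0,r}(a,\{z\})^2\,\partial_zh(r,z)^2\,\dd r .
\end{equation}
This is \cite[Lemma 4.2]{DDP23}, extended from compactly supported test functions by approximation. The martingale is continuous, and all its moments are finite by Jensen's inequality. We abbreviate the Burkholder--Davis--Gundy inequality to BDG.

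\smallskip
\emph{Discrete approximation.} For small $\e$, let $\nu_\e$ be the image of $\nu$ under the nearest-point projection onto $[\sqrt\e,1-\sqrt\e]$. Let $\mu_\e$ be the probability measure with mean $\frac12$ that equals $\e\nu_\e(\dd q)/(q(1-q))$ on $(0,1)$ and has atoms at $0$ and $1$. Consider nearest-neighbor walks with space step $\e$ and time step $\e^2$, whose right-jump probabilities $\omega$ are independent over space-time sites with law $\mu_\e$. Their $n$-point motions converge to those of the flow whenever the starting points converge; see \cite{HW09} and \cite[Section 1.3 and Appendix A]{SSS14}. Gaussian laws have no atoms, so all joint moments of the quenched tail probabilities converge too. Let $\triangle:=\{\alpha_1,\alpha_2\ge0,\ \alpha_1+\alpha_2\le1\}$. The integral formula for second divided differences gives, for $G\in C^2[0,1]$,
\begin{equation}\label{div}
\int G\,\dd\mu_\e=\frac{G(0)+G(1)}2-\e\int\nu_\e(\dd q)\int_\triangle G''(\alpha_1q+\alpha_2)\,\dd\alpha .
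\end{equation}

\emph{Duality.} In the discrete model, the increments of a tail probability in its starting point evolve backward in time as the law of a walk with right-jump probabilities $1-\omega$. Passing to the limit in the moments gives the following known fact \cite{SSS14,Yu16}. For $s\le u$ and $b\in\R$ there is a random probability measure $\hat K_{u,s}(b,\cdot)$ with
\begin{equation}\label{dual}
K_{s,u}(y,[b,\infty))=\hat K_{u,s}(b,(-\infty,y]).
\end{equation}
It has the law of the flow run backward in time, with characteristic measures reflected about $\frac12$. This flow is admissible if $K$ is. In particular, tails are nondecreasing in the starting point. Identity \eqref{dual} and the flow property hold almost surely for fixed arguments. By Fubini's theorem they also hold after integration against an independent random measure, and we use them only in this way.

\subsection{Moment bounds}
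Fix a starting point $a$ and put
\[
Z_s^\mu(\dd z):=e^{\mu(z-a)-\mu^2s/2}K_{0,s}(a,\dd z),\qquad Q_\tau^\mu:=\int_0^\tau\sum_zZ^\mu_s(\{z\})^2\dd s .
\]
The first lemma is a variant of the intersection time estimates of \cite{DDP23}.

\begin{lem}\label{occ}
For $p\ge2$ there are $c,C$ such that $\|Q_\tau^\mu\|_p\le C\sqrt\tau$ whenever $\mu^4\tau\le c$.
\end{lem}

\begin{proof}
Take a two-point motion from any starting points. Let $U=X-X'$, and let $N$ be the increment of $X+X'$ from time $0$. By \eqref{pair} and Tanaka's formula,
\[
V_\tau\le|U_\tau-U_0|+\Big|\int_0^\tau\operatorname{sgn}(U)\,\dd U\Big| .
\]
Both martingales on the right have bracket at most $2\tau$ and are orthogonal to $N$. They remain martingales under the law $\Pr^\mu$ with density $\exp(\mu N_s-\mu^2s-\mu^2V_s)$. Hence $V_\tau/\sqrt\tau$ has Gaussian tails under $\Pr^\mu$. For $\mu^4\tau\le1$ we get
\[
\Ex\int_0^\tau e^{\mu N_s-\mu^2s}\dd V_s=\Ex^\mu\int_0^\tau e^{\mu^2V_s}\dd V_s\le C\sqrt\tau .
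\]
Drop the superscript $\mu$ and let $\mathcal F_s$ be generated by the flow up to time $s$. By the flow property, $\Ex[Q_\tau-Q_s\mid\mathcal F_s]\le C\sqrt\tau\,Z_s(\R)^2$. With $Z_*:=\sup_{s\le\tau}Z_s(\R)$, Garsia's argument gives
\[
\Ex Q_\tau^p=p(p-1)\,\Ex\int_0^\tau(Q_\tau-Q_s)Q_s^{p-2}\dd Q_s\le C\sqrt\tau\,\Ex[Z_*^2Q_\tau^{p-1}] .
\]
By \eqref{mart}, $Z_s(\R)$ has bracket $\mu^2Q_s$. H\"older's inequality and BDG now yield $\|Q_\tau\|_p\le C\sqrt\tau(1+\mu^2\|Q_\tau\|_p)$. The norm is finite by Jensen's inequality, so the claim follows for small $c$.
\end{proof}

Next we bound the local mass $M_\tau(a,y):=\int K_{0,\tau}(a,\dd z)e^{-|z-y|}$.

\begin{lem}\label{loc}
For $p\ge2$ there are $c,C$ such that for $\tau\ge0$ and $|v|\le c(1+\tau)^{-1/4}$,
\[
\|M_\tau(a,y)\|_p\le\frac C{\sqrt{1+\tau}}\exp\Big(\frac{v^2\tau}2-v(y-a)-\frac{c|y-a-v\tau|}{\sqrt{1+\tau}}\Big).
\]
\end{lem}

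\begin{proof}
Take $a=0$. It suffices to show that for $|\mu|\le2c(1+\tau)^{-1/4}$,
\begin{equation}\label{loc2}
\|M_\tau(0,y)\|_p\le C(1+\tau)^{-1/2}e^{\mu^2\tau/2-\mu y},
\end{equation}
since we may then choose $\mu=v\pm c(1+\tau)^{-1/2}$. Fix a large constant $r_0\ge4$. For $\tau\le r_0^2$, Jensen's inequality gives $\|M_\tau(0,y)\|_p\le Ce^{-|y|}$, which is enough. Assume $\tau>r_0^2$. The functions
\[
h_w(s,z):=e^{\mu z-\mu^2s/2}\,\hp_{\tau-s}(z-\mu s-w),\qquad w\in\R,
\]
solve the backward heat equation. For $0<r\le\sqrt\tau$ let
\[
D(r):=\sup_w\Big\|\int K_{0,\tau-r^2}(0,\dd z)\,h_w(\tau-r^2,z)\Big\|_p .
\]
Then $D(\sqrt\tau)\le\tau^{-1/2}$. Write $s_0=\tau-r^2$. Since $e^{-|\cdot|/r}\le C\,\hp_{r^2}*e^{-|\cdot|/r}$, Minkowski's inequality gives
\begin{equation}\label{expD}
\Big\|\int Z^\mu_{s_0}(\dd z)\,r^{-1}e^{-|z-\mu s_0-w|/r}\Big\|_p\le CD(r).
\end{equation}

Let $r\ge r_0$, $s_1=\tau-r^2/4$ and $z_0\in\R$. Put $\xi=z_0-\mu s_0-w$ and $\mu'=\mu-\operatorname{sgn}(\xi)/r$. For $s\in[s_0,s_1]$,
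\begin{align*}
|\partial_zh_w(s,z)|&\le C(|\mu|+r^{-1})\,r^{-1}e^{\mu z-\mu^2s/2}e^{-|z-\mu s-w|/r}\\
&\le C(|\mu|+r^{-1})\,r^{-1}e^{-|\xi|/r}e^{\mu z_0-\mu^2s_0/2}\,e^{\mu'(z-z_0)-\mu'^2(s-s_0)/2}.
\end{align*}
If $r_0$ is large and $c$ is small, then $\mu'^4r^2$ is small. By \eqref{mart}, BDG and Lemma \ref{occ},
\[
\Big\|\int K_{s_0,s_1}(z_0,\dd z)h_w(s_1,z)-h_w(s_0,z_0)\Big\|_p\le C(|\mu|r^{1/2}+r^{-1/2})\,r^{-1}e^{-|\xi|/r}e^{\mu z_0-\mu^2s_0/2}.
\]
Integrate against $K_{0,s_0}(0,\dd z_0)$, using Minkowski's inequality conditionally on $\mathcal F_{s_0}$ and then \eqref{expD}. This gives
\[
D(r/2)\le\big(1+C|\mu|r^{1/2}+Cr^{-1/2}\big)D(r).
\]
We iterate from $r=\sqrt\tau$ until $r\in[r_0/2,r_0)$. The product of the factors is bounded because $|\mu|\tau^{1/4}\le1$, so $D(r)\le C\tau^{-1/2}$ for this last $r$. Finally, by Jensen's inequality,
\[
\Big\|\int K_{s_0,\tau}(z_0,\dd z)e^{-|z-y|}\Big\|_p\le Ce^{-|z_0-y|}\le Ce^{\mu(z_0-y)}e^{-|z_0-y|/r}.
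\]
One more use of \eqref{expD} proves \eqref{loc2}.
\end{proof}

\begin{lem}\label{low}
For $p\ge2$ there are $c,C$ such that if $\tau\ge1$, $\tau^{-1/2}\le v\le c\tau^{-1/4}$ and $d\le v\tau$, then
\[
\big\|\big(\Psi_\tau(d)-K_{0,\tau}(a,[a+d,\infty))\big)_+\big\|_p\le Cv\tau^{1/4}\,\Psi_\tau(d).
\]
\end{lem}

\begin{proof}
Take $a=0$ and put $w=d_+/\tau$. By \eqref{gauss}, $e^{-w^2\tau/2}\le Cv\sqrt\tau\,\Psi_\tau(d)$. Let $\phi$ be a translate of a fixed smooth nondecreasing step, equal to $0$ on $(-\infty,d]$ and to $1$ on $[d+1,\infty)$. Set $h(s,\cdot)=\hp_{\tau-s}*\phi$. Then
\[
\Psi_\tau(d)-h(0,0)\le\tau^{-1/2}e^{-w^2\tau/2}\le Cv\Psi_\tau(d).
\]
Since $\phi\le\ind_{[d,\infty)}$, it remains to bound the increment of the martingale \eqref{mart}. With $u=\tau-s$,
\[
|\partial_zh(s,z)|\le B_s(z):=\frac C{\sqrt{1+u}}\exp\Big(\frac{w^2u}2-w(d-z)-\frac{|d-z-wu|}{\sqrt{1+u}}\Big).
\]
The function $\log B_s$ is $2$-Lipschitz. So the bracket is at most $C\int_0^\tau\int M_s(0,y)^2B_s(y)^2\,\dd y\,\dd s$. By Lemma \ref{loc}, its $L^{p/2}$ norm is at most
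\[
Ce^{-w^2\tau}\int_0^\tau\frac{\sqrt{1+\min(s,\tau-s)}}{(1+s)(1+\tau-s)}\,\dd s\le Ce^{-w^2\tau}\tau^{-1/2}.
\]
By BDG the increment has $L^p$ norm at most $C\tau^{-1/4}e^{-w^2\tau/2}\le Cv\tau^{1/4}\Psi_\tau(d)$.
\end{proof}

\section{Delocalization at long times}\label{sec3}

In this section $\delta$ is fixed, $t$ is a large integer, $t^{-1/4}\le\la\le t^{-\delta}$ and $x\le\la t$. The flow is admissible and $Y:=K_{0,t}(0,[x,\infty))$. An event holds \emph{with overwhelming probability} (w.o.p.) if for every $A$ its complement has probability at most $C_A\la^A$, uniformly in all other parameters. An intersection of $t$ such events again holds w.o.p. We set
\[
\ell_0:=\lceil\la^{-3}\rceil,\qquad R:=\lceil2/\delta\rceil+1,\qquad \rho_s:=K_{0,s}(0,\cdot),\qquad\hat\rho_u:=\hat K_{t,u}(x,\cdot).
\]
For $I=[s,u]\subset[0,t]$, let $\cG_I$ be generated by the flow on $[0,s]$ and on $[u,t]$. Let $\fm_I(\dd a,\dd b):=\rho_s(\dd a)\hat\rho_u(\dd b)$, and write $d=b-a$ under this measure. By \eqref{dual},
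\begin{equation}\label{YI}
Y=\int K_{s,u}(a,[b,\infty))\,\dd\fm_I,\qquad Y_I:=\Ex[Y\mid\cG_I]=\int\Psi_{|I|}(d)\,\dd\fm_I>0 .
\end{equation}

\subsection{Control of the slope}

\begin{lem}\label{crude}
Let $\tau=u-s\in[\ell_0,t]$ and $d=b-a\le R\la\tau$. Then w.o.p.
\[
K_{s,u}(a,[b,\infty))\ge\exp\big(-d_+^2/2\tau-\la^{11/4}\tau\big).
\]
\end{lem}

\begin{proof}
We may assume $d\ge0$. Cut the segment from $(s,a)$ to $(u,b)$ into $n=\lfloor\tau/\ell_0\rfloor$ equal pieces of duration $L\in[\ell_0,2\ell_0]$. By monotonicity in the starting point, the tail is at least the product of the $n$ tails over these pieces. Lemma \ref{low} applies with $v=R\la$ and any $p$, since $vL^{1/4}\le C\la^{1/4}$. So w.o.p.\ each factor is at least
\[
\tfrac12\Psi_L(d/n)\ge c\la^{1/2}e^{-d^2/(2n\tau)}.
\]
To finish, note that $n\log(C/\la)\le\la^{11/4}\tau$.
\end{proof}

The weight of pairs $(a,b)$ with slope above $v$ is measured by
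\[
\Theta_I(v):=\int\ind_{\{d>v|I|\}}\,e^{v^2|I|/2-vd}\,\dd\fm_I .
\]

\begin{lem}\label{slope}
If $|I|\ge\ell_0$, then w.o.p.\ $\Theta_I(R\la)\le e^{-1/(9\la)}Y_I$.
\end{lem}

\begin{proof}
Choose $I=I_0\subset\dots\subset I_{R-1}=[0,t]$ with lengths $\tau_{j+1}\le\la^{-1/2}\tau_j$. Put $v_j=(R-j)\la$ and $\Theta_j=\Theta_{I_j}(v_j)$. Then $\Theta_{R-1}=0$, because $x\le\la t$. For $0\le\mu\le v_{j+1}$,
\[
\ind_{\{d>v_j\tau_j\}}e^{v_j^2\tau_j/2-v_jd}\le e^{\mu^2\tau_j/2-\mu d-(v_j-\mu)^2\tau_j/2}\le e^{-\la^2\tau_j/2}\,e^{\mu^2\tau_j/2-\mu d}.
\]
Given $\cG_{I_{j+1}}$, the mean of $\fm_{I_j}$ is obtained from $\fm_{I_{j+1}}$ by adding independent Gaussians of total variance $\tau_{j+1}-\tau_j$ to the two coordinates. For each pair under $\fm_{I_{j+1}}$ we choose $\mu=\min(d_+/\tau_{j+1},v_{j+1})$. This gives
\[
\Ex[\Theta_j\mid\cG_{I_{j+1}}]\le e^{-\la^2\tau_j/2}(\Theta_{j+1}+\Xi),\qquad \Xi:=\int\ind_{\{d\le v_{j+1}\tau_{j+1}\}}e^{-d_+^2/2\tau_{j+1}}\dd\fm_{I_{j+1}} .
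\]
The measure $\fm_{I_{j+1}}$ is independent of the flow on $I_{j+1}$. By Fubini's theorem and Markov's inequality, w.o.p.\ the pairs for which Lemma \ref{crude} fails contribute at most half of $\Xi$. On that event \eqref{YI} gives
\[
\Xi\le2e^{\la^{11/4}\tau_{j+1}}Y\le2e^{\la^{9/4}\tau_j}Y .
\]
Since $\la^2\tau_j\ge1/\la$, Markov's inequality shows that w.o.p.
\[
\Theta_j\le e^{-3\la^2\tau_j/8}(\Theta_{j+1}+\Xi)\le e^{-1/(4\la)}(\Theta_{j+1}+Y).
\]
Hence $\Theta_0\le2e^{-1/(4\la)}Y$ w.o.p. Also $Y\le e^{1/(8\la)}Y_I$ w.o.p., again by Markov's inequality.
\end{proof}

\subsection{The overlap of the flow with its dual}
For $s\in\{0,\dots,t-1\}$ define
\[
\Pi_s(y):=\int e^{-|a-y|}\rho_s(\dd a)\int e^{-|b-y|}\hat\rho_{s+1}(\dd b),\qquad\kappa_s:=\frac1{1+\min(s,t-1-s)} .
\]

\begin{prop}[Delocalization]\label{deloc}
Fix $n\in\mathbb N$. For each $s$ there are a random variable $y_*>0$ and an event $\cE$, defined in terms of the flow outside $[s,s+1]$ only, such that $\cE$ and $\{Y\ge y_*\}$ hold w.o.p.\ and
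\[
\Ex\Big[\ind_\cE\,y_*^{-j}\int\Pi_s(y)^j\dd y\Big]\le C\la^j(\la^4+\kappa_s)^{(j-1)/2},\qquad 1\le j\le n .
\]
\end{prop}

\begin{proof}
Let $\ell_i=2^i\ell_0$ for $0\le i\le N$, where $N$ is the largest index with $\ell_N\le c_0\la^{-4}$. We take $c_0\le\frac14$ so small that Lemmas \ref{loc} and \ref{low} apply with $p=8n$, speeds up to $R\la$, and times up to $3\ell_N$. Put
\[
I_i=[s-\ell_i,s+1+\ell_i]\cap[0,t],\qquad Y_i=Y_{I_i},\qquad\cG_i=\cG_{I_i},\qquad y_*=Y_0/2 .
\]
The event $B_i:=\{\Theta_{I_i}(R\la)\le e^{-1/(9\la)}Y_i\}$ lies in $\cG_i$ and holds w.o.p. Call a pair $(a,b)$ \emph{steep} if $d>R\la|I_i|$, and \emph{regular} otherwise.

\smallskip
\noindent\textbf{Step 1: lower tails.} Use Lemma \ref{low} for the regular pairs in \eqref{YI}, and the upper bound in \eqref{gauss} for the steep ones. On $B_i$ this gives
\[
\Ex[(Y_i-Y)_+^p\mid\cG_i]^{1/p}\le C(\la^4\ell_i)^{1/4}Y_i .
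\]
For $i=0$ we may take any $p$, as $\la^4\ell_0\le2\la$. Hence $Y\ge y_*$ w.o.p. Since $Y_0=\Ex[Y\mid\cG_0]$ and $\cG_i\subset\cG_0$, Jensen's inequality allows us to replace $Y$ by $Y_0$ in the display. With $p=8n$ we obtain
\begin{equation}\label{fail}
\Pr\big(B_i\cap\{Y_0<Y_i/2\}\big)\le C(\la^4\ell_i)^{2n}.
\end{equation}

\noindent\textbf{Step 2: one window.} Fix $i$. Let $\tau=|I_i|$, $\tau_1=\min(\ell_i,s)$, $\tau_2=\min(\ell_i,t-1-s)$ and $\tau_*=\min(\tau_1,\tau_2)$. Then $\tau=\tau_1+\tau_2+1$ and $\max(\tau_1,\tau_2)=\ell_i$. By the flow property,
\[
\Pi_s(y)=\int M(a,y)\hat M(b,y)\,\dd\fm_{I_i},
\]
where $M$ is the local mass of the flow after time $\tau_1$ and $\hat M$ is that of the dual flow after time $\tau_2$. These are independent of each other and of $\cG_i$. Split the integral as $\Pi_i^{\rm reg}+\Pi_i^{\rm st}$ according to the type of the pair.

For a regular pair let $w=d_+/\tau$. Apply Lemma \ref{loc} with $v=w$ to $M$ and with $v=-w$ to $\hat M$, and use $e^{-w^2\tau/2}\le C\la\sqrt\tau\,\Psi_\tau(d)$. For some $y_0=y_0(a,b)$ we find
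\[
\|M(a,y)\hat M(b,y)\|_{2j}\le C\la\,\Psi_\tau(d)\,(1+\tau_*)^{-1/2}e^{-c|y-y_0|/\sqrt{1+\tau_*}} .
\]
We have $(1+\tau_*)^{-1}\le\ell_i^{-1}+\kappa_s$. Minkowski's inequality, first in $(a,b)$ and then in $y$, gives
\begin{equation}\label{reg}
\Ex\Big[\Big(\int(\Pi_i^{\rm reg})^j\dd y\Big)^2\,\Big|\,\cG_i\Big]^{1/2}\le C\la^jY_i^j(\ell_i^{-1}+\kappa_s)^{(j-1)/2}.
\end{equation}

For the steep part, note that $\int e^{-|z-y|-|z'-y|}\dd y\le Ce^{-R\la(z'-z)}$ for all $z,z'$. Therefore $\Ex[\int\Pi_i^{\rm st}\dd y\mid\cG_i]\le C\Theta_{I_i}(R\la)$. It follows that
\[
\cE:=\bigcap_{i\le N}\Big(B_i\cap\Big\{\int\Pi_i^{\rm st}\dd y\le e^{-1/(10\la)}Y_i\Big\}\Big)
\]
holds w.o.p. The logarithm of $\Pi_i^{\rm st}$ is $2$-Lipschitz, so $\sup\Pi_i^{\rm st}\le C\int\Pi_i^{\rm st}\dd y$. Thus $\int(\Pi_i^{\rm st})^j\dd y\le Ce^{-j/(10\la)}Y_i^j$ on $\cE$.

\smallskip
\noindent\textbf{Step 3: choice of the window.} Let $i_*$ be the largest $i\le N$ with $Y_0\ge Y_i/2$. Then
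\[
\Pr(\cE\cap\{i_*=i\})\le C(\la^4\ell_i)^{2n}.
\]
For $i<N$ this is \eqref{fail} at $i+1$, and for $i=N$ it is trivial. On $\{i_*=i\}$ we have $y_*\ge Y_i/4$. By the Cauchy--Schwarz inequality and \eqref{reg}, the expectation in the proposition is at most
\[
Ce^{-j/(10\la)}+C\la^j\sum_{i\le N}(\la^4\ell_i)^n(\ell_i^{-1}+\kappa_s)^{(j-1)/2}.
\]
Now use $\ell_i^{-1}+\kappa_s\le(\la^4\ell_i)^{-1}(\la^4+\kappa_s)$ and sum the geometric series.
\end{proof}

\section{Comparison of flows}\label{sec4}

\subsection{Replacement in one time interval}
For $y,d\ge0$ and $q\in[0,1]$ define
\[
\Delta_g(y,d;q):=d^2\int_\triangle g''\big(y+(\alpha_1q+\alpha_2)d\big)\,\dd\alpha .
\]

\begin{lem}\label{slab}
Let $\rho,\hat\rho$ be probability measures on $\R$. Put $\varrho=\rho*e^{-|\cdot|}$, $\hat\varrho=\hat\rho*e^{-|\cdot|}$ and $\Pi=\varrho\hat\varrho$, and let
\[
Y=\iint K_{0,1}(a,[b,\infty))\,\rho(\dd a)\hat\rho(\dd b).
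\]
Let $g\in C_b^3([0,\infty))$ and $c_j\ge0$, and suppose $\int\Delta_g(y,d;q)(\nu'-\nu)(\dd q)\le\sum_{j=1}^nc_jd^j$ for all $y,d\ge0$. Then
\[
\Ex_\nu g(Y)-\Ex_{\nu'}g(Y)\le C(n)\sum_{j=1}^nc_j\int\Pi(y)^j\dd y .
\]
\end{lem}

\begin{proof}
By truncation we may take $\rho,\hat\rho$ to be compactly supported, of mass at most one. Use the discrete model of Section \ref{sec21} with an even number $N=\e^{-2}$ of steps. Round $\rho$ to the even multiples of $\e$ and $\hat\rho$ to the odd multiples. This changes $\Pi$ by a factor $1+O(\e)$. The discrete version $Y^\e\in[0,1]$ converges to $Y$ in moments, hence in law.

Change the law of the environment from $\mu_\e$ to $\mu'_\e$ one site at a time. Consider the site $z$ at step $i$. As a function of its variable $\omega$,
\[
Y^\e=y+\omega d,\qquad d=\rho_i(z)\hat\rho_{i+1}(z),
\]
where $\rho_i$ is the forward mass, $\hat\rho_{i+1}$ is the dual mass, and $y,d$ do not depend on $\omega$. Replacing $\nu,\nu'$ by $\nu_\e,\nu_\e'$ changes the integral in the hypothesis by $O(\sqrt\e\,\|g'''\|_\infty d^3)$. In view of \eqref{div}, it suffices to prove that for each $j\ge1$,
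\begin{equation}\label{sites}
\e\sum_{i,z}\Ex\big[\rho_i(z)^j\hat\rho_{i+1}(z)^j\big]\le C(j)\int\Pi^j\dd y .
\end{equation}

Let $K_i^\e$ be the quenched $i$-step kernel. Its mean $P_i$ is the simple random walk kernel, in every intermediate environment. By Jensen's inequality and $K_i^\e\le1$,
\[
\rho_i(z)^j\le\varrho(z)^{j-1}\sum_a\rho(a)K_i^\e(a,z)e^{(j-1)|a-z|},
\]
and $\varrho(z)\le e^{|a-z|}\varrho(a)$. The same bounds hold for the dual mass, which is independent of the forward mass. So the expectation in \eqref{sites} is at most
\[
\sum_{a,b}\rho(a)\hat\rho(b)\varrho(a)^{j-1}\hat\varrho(b)^{j-1}P_i(z-a)P_{N-1-i}(z-b)\,e^{2j(|a-z|+|b-z|)} .
\]
One of the two walks takes at least $(N-1)/2$ steps, so its kernel is at most $C\e e^{-c|\cdot|^2}$. The other has bounded exponential moments. The sum over $z$ of the last three factors is therefore at most $C\e e^{-j|a-b|}$. There are $\e^{-2}$ values of $i$, and $\hat\varrho(b)\le e^{|a-b|}\hat\varrho(a)$. Hence the left side of \eqref{sites} is at most
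\[
C\sum_a\rho(a)\Pi(a)^{j-1}\hat\varrho(a)\le C\int\sum_a\rho(a)e^{-|a-y|}\,\Pi(y)^{j-1}\hat\varrho(y)\,\dd y=C\int\Pi^j\dd y .
\]
The inequality holds because $\log\Pi$ and $\log\hat\varrho$ are Lipschitz.
\end{proof}

\subsection{Proof of Theorem \ref{comp}}
Fix $m\ge1$ and put $k=m+2$. Given $y_*>0$, let $L(y)=\log y$ for $y\ge y_*$. On $[0,y_*]$ let $L$ be the Taylor polynomial of the logarithm at $y_*$ of degree $k+1$. For $y<y_*$ all terms of the polynomial $L^{(j)}(y)$ have the same sign. Thus, with $\bar y=\max(y,y_*)$,
\begin{equation}\label{Lder}
\bar y^{-j}\le(-1)^{j-1}L^{(j)}(y)\le C\bar y^{-j},\qquad1\le j\le k+1 .
\end{equation}
For $f\in C_b^{k+1}(\R)$ let $g=f\circ L$, $N_1=\|f'\|_\infty$ and $N_2=\max_{2\le j\le k+1}\|f^{(j)}\|_\infty$. The chain rule gives
\begin{equation}\label{gder}
g^{(j)}(y)=f'(L(y))L^{(j)}(y)+O(N_2y_*^{-j}),\qquad 1\le j\le k+1 .
\end{equation}

\begin{prop}\label{onesided}
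Let $t,\la,x$ be as in Section \ref{sec3}, and let $\nu,\nu'$ have masses in $[\frac14,1]$. Suppose there are $c_j\ge0$ such that for all $y_*>0$ and $y,d\ge0$,
\[
\int\Delta_g(y,d;q)(\nu'-\nu)(\dd q)\le\sum_{j=1}^{k+1}c_j(d/y_*)^j .
\]
Then
\[
\Ex f(\log Y^\nu(t,x))-\Ex f(\log Y^{\nu'}(t,x))\le C\sum_{j=1}^{k+1}c_j\big(\la^{3j-2}t+\la^j\log t\big)+C\|f\|_\infty/t .
\]
\end{prop}

\begin{proof}
Let $Y^{(s)}$ be the tail for the admissible flow with measure $\nu$ on $[0,s]$ and $\nu'$ on $[s,t]$. Couple $Y^{(s+1)}$ and $Y^{(s)}$ so that their flows agree outside $[s,s+1]$. Take $y_*$ and $\cE$ from Proposition \ref{deloc} with $n=k+1$; they are the same for the two flows. For both tails, $f(\log Y)=g(Y)$ w.o.p., and $|g|\le\|f\|_\infty$. On $\cE$, apply Lemma \ref{slab} conditionally on the flow outside $[s,s+1]$. We obtain
\[
\Ex f(\log Y^{(s+1)})-\Ex f(\log Y^{(s)})\le C\sum_jc_j\la^j(\la^4+\kappa_s)^{(j-1)/2}+C\|f\|_\infty/t^2 .
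\]
Sum over $s$. For $j\ge3$ we have $\sum_s\kappa_s^{(j-1)/2}\le C\log t$. For $j=2$ we have $\sum_s\kappa_s^{1/2}\le C\sqrt t\le C\la^2t$. The case $j=1$ is immediate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
By \eqref{scaling}, after changing $\la$ by a constant factor and halving $\delta$, we may assume that $t$ is an integer and that the common mass lies in $[\frac14,1]$. Taylor expansion of $g''$ at $y$ gives, for $i\le m$,
\begin{equation}\label{taylor}
\Delta_g(y,d;q)=\sum_{l=0}^iP_l(q)\,g^{(l+2)}(y)\,d^{l+2}+O\big(\|g^{(i+3)}\|_\infty d^{i+3}\big).
\end{equation}
Here $P_l(q)=\frac1{l!}\int_\triangle(\alpha_1q+\alpha_2)^l\dd\alpha$ is a polynomial of degree $l$ with leading coefficient $1/(l+2)!$. Take $i=m-1$. The sum integrates to zero against $\nu'-\nu$. By \eqref{Lder} and \eqref{gder}, Proposition \ref{onesided} applies with $c_k=C(N_1+N_2)$ and all other $c_j=0$. It applies equally with $\nu$ and $\nu'$ exchanged. Since $3k-2=3m+4$, the theorem follows.
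\end{proof}

\section{The uniform flow at small velocities}\label{sec5}

\begin{prop}\label{unif}
Theorem \ref{main}(a) holds for $\nu=\fu$, whenever $t^{3/4}\ll x\ll t$.
\end{prop}

By \eqref{scaling} we take $\sigma=1$, so that $\nu(\dd q)=\frac12\dd q$. In this section all contour integrals and Fredholm determinants are taken with respect to $\dd w/(2\pi i)$.

\subsection{The Fredholm determinant}
Let $G(w):=\Gamma(w)\exp(x\psi(w)+\frac t2\psi'(w))$, and let $\mathcal C$ be the positively oriented circle with center and radius $\frac14$. By \cite[Theorem 1.11]{BR20}, for $x>0$ and $u<0$,
\begin{equation}\label{BR}
\Ex e^{uY}=\det(I+\cK)_{\mathcal C},\qquad\cK(w,w')=-\int_{\frac12+i\R}\frac{\pi(-u)^\xi}{\sin\pi\xi}\,\frac{G(w)}{G(w+\xi)}\,\frac1{w+\xi-w'}\,\frac{\dd\xi}{2\pi i}.
\end{equation}
The decay of $1/\Gamma$ allows us to close the contour to the right, which gives
\begin{equation}\label{series}
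\cK(w,w')=\sum_{n\ge1}\frac{u^nG(w)}{G(w+n)}\,\frac1{w+n-w'},\qquad \frac{G(w)}{G(w+1)}=\frac1w\,e^{-x/w+t/(2w^2)} .
\end{equation}
We use the series to define $\cK$ for $\Re w\ge0$, $w\ne0$ and $w'-w\notin\{1,2,\dots\}$.

Let $v=x/t$, and let $\theta\sim1/v$ be the maximizer in the definition of $J(v)$. Then
\[
H(z):=v\psi(z)+\tfrac12\psi'(z)-J(v)z
\]
satisfies $H'(\theta)=H''(\theta)=0$. Put $T=t/\theta^4\to\infty$ and $\eta=(T/2)^{-1/3}$. Fix $r\in\R$ and set
\[
A=tJ(v)+\psi(\theta)-r/\eta,\qquad u=-e^A,\qquad h(z)=\log G(z)-Az .
\]
For points $z,w,w'$ we write $Z=(z-\theta)/\eta$, and define $W,W'$ in the same way.

By Stirling's formula, $\theta^2H'(\theta\zeta)\to-(\zeta-1)^2/(2\zeta^2)$ locally uniformly on $\mathbb C\setminus(-\infty,0]$. Both sides have a double zero at $\zeta=1$, so their ratio tends to $1$ locally uniformly. Two facts follow. First, $H''\le0$ on $[\theta,\theta+2\eta]$. Second, uniformly for $z/\theta$ in compact subsets of $\mathbb C\setminus(-\infty,0]$,
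\begin{equation}\label{hprime}
\eta h'(z)=-Z^2(\theta/z)^2(1+o(1))+r+o(1).
\end{equation}

\subsection{Contours and kernel estimates}
Let $\gamma_R$ be the upward polygonal path with vertices
\[
-\tfrac{2i}3\theta,\qquad(\tfrac34-\tfrac i2)\theta,\qquad\theta,\qquad(\tfrac34+\tfrac i2)\theta,\qquad\tfrac{2i}3\theta .
\]
Let $\gamma_0$ be its image under horizontal contraction by the factor $1/(2\theta)$. Let $\gamma_L$ be the downward segment of the imaginary axis joining their endpoints. Let $\Omega$ be the set of $z$ on or to the right of $\gamma_R$ with $\Re z\le\theta$ and $|\Im z|\le2\theta/3$.

For $\Im z>0$, let $\alpha=\arg((z-\theta)/z)$ be the angle that $[0,\theta]$ subtends at $z$. The number $-Z^2(\theta/z)^2$ has argument $2\alpha+180^\circ$. Elementary trigonometry gives $\alpha\in[56^\circ,117^\circ]$ on $\Omega$. The first side of $\gamma_R$ above $\theta$ has direction $116.6^\circ$ (to one decimal), and $\alpha\in[82^\circ,117^\circ]$ on it. The second has direction $167.5^\circ$, and $\alpha\in[56^\circ,90^\circ]$ on it. On both sides, $2\alpha$ plus the direction lies in $[279^\circ,351^\circ]$. So \eqref{hprime} and conjugation symmetry give
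\begin{equation}\label{descent}
\Re(h(w)-h(\theta))\le C-c|W|^3\quad(w\in\gamma_R),\qquad\eta\Re h'(z)\ge c|Z|^2-C\quad(z\in\Omega).
\end{equation}
The second bound persists for $\theta\le\Re z\le\theta+2\eta$ and $\frac12\le|\Im z|\le2\theta/3$. Let $\Lambda$ consist of $\gamma_R$ and of the points of $1+\gamma_L$ that lie to the right of $\gamma_R$. The added points are within distance $2$ of the endpoints of $\gamma_R$, so by \eqref{hprime} the first bound holds on all of $\Lambda$.

For the inner integral we use a vertical line, as in \cite{BC17,BR20}. We claim that
\begin{equation}\label{vertical}
\Re(h(a+iy)-h(\theta))\ge-C-\pi|y|/2,\qquad a\in[\theta+\eta,\theta+2\eta],\ y\in\R .
\end{equation}
Indeed, the series for $\psi$ and $\psi'$, summed over $l\in\{a,a+1,\dots\}$, give
\[
\Re H(a+iy)-H(a)=\sum_l\frac{y^2}{l^2+y^2}\Big(\frac vl-\frac{3l^2+y^2}{2l^2(l^2+y^2)}\Big)\ge y^2\sum_l\frac{l^2}{l^2+y^2}\Big(\frac v{l^3}-\frac3{2l^4}\Big).
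\]
The last bracket changes sign once, from negative to positive, and its sum over $l$ is $-H''(a)/2\ge0$. The weight $l^2/(l^2+y^2)$ increases with $l$, so the right side is nonnegative. Moreover,
\[
\Big|\frac{\Gamma(a)}{\Gamma(a+iy)}\Big|^2=\prod_l\Big(1+\frac{y^2}{l^2}\Big)\le\frac{\sinh\pi y}{\pi y}\le e^{\pi|y|},
\]
and $h(a)-h(\theta)=O(1)$ by \eqref{hprime}. This proves \eqref{vertical}.

\begin{lem}\label{kernel}
For $w\in\Lambda$ and $w'\in\gamma_L\cup\gamma_R$ we have $\eta|\cK(w,w')|\le Ce^{-c|W|^2}$. Moreover, $\det(I+\cK)_{\gamma_R}\to\Pr(\chi\le r)$.
\end{lem}

\begin{proof}
Choose $a\in\{\theta+\eta,\theta+2\eta\}$ with $\dist(a-\Re w,\mathbb Z)\ge\eta/2$, taking the first value when possible. By the residue theorem, \eqref{series} equals
\begin{equation}\label{split}
\sum_{1\le n<a-\Re w}\frac{(-1)^ne^{h(w)-h(w+n)}}{w+n-w'}-\int_{a+i\R}\frac\pi{\sin\pi(z-w)}\,\frac{e^{h(w)-h(z)}}{z-w'}\,\frac{\dd z}{2\pi i}.
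\end{equation}
The sum is empty unless $\Re w\le\theta-\frac12$. In that case $|\Im w|\ge c|w-\theta|$, and \eqref{descent} gives $\Re(h(w+n)-h(w))\ge cn|W|^2/\eta$. Also $|w+n-w'|\ge c$, because $\gamma_R$ is a Lipschitz graph over the imaginary axis. So the sum is at most $Ce^{-c|W|^2}$.

On the line $z=a+iy$ we have $|z-w'|\ge c(\eta+|y|)$ and
\[
\frac1{|\sin\pi(z-w)|}\le Ce^{-\pi|y-\Im w|}\Big(1+\frac1{\eta+|y-\Im w|}\Big).
\]
By \eqref{descent} and \eqref{vertical}, $\eta$ times the integral in \eqref{split} is at most
\[
Ce^{-c|W|^3+\pi\eta|W|}\int_\R\frac{\eta\,e^{-\pi|y|/2}}{\eta+|y|}\Big(1+\frac1{\eta+|y-\Im w|}\Big)\dd y\le Ce^{-c|W|^2}.
\]
This proves the first claim.

For bounded $W,W'$ the sum in \eqref{split} is empty and $a=\theta+\eta$. In the variable $Z$, the integrand of $\eta\cK$ is bounded by $C(1+|Z|)^{-2}$. Hence \eqref{hprime} gives
\[
\eta\cK(w,w')\to-\int_{1+i\R}\frac{e^{Z^3/3-rZ-W^3/3+rW}}{(Z-W)(Z-W')}\,\frac{\dd Z}{2\pi i}.
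\]
By Hadamard's inequality and the first claim, the determinants converge too. Write $(Z-W')^{-1}=\int_0^\infty e^{-s(Z-W')}\dd s$ and use $\det(I-AB)=\det(I-BA)$. The limit becomes the Fredholm determinant of the Airy kernel on $(r,\infty)$, which is $\Pr(\chi\le r)$.
\end{proof}

\subsection{Removing the left part of the contour}

\begin{proof}[Proof of Proposition \ref{unif}]
\textbf{Step 1: factorization.} The kernel \eqref{series} is analytic when both arguments lie in the strip $0\le\Re w\le\frac12$ with $0$ removed. It decays rapidly as $w\to0$ between $\mathcal C$ and the imaginary axis, since $0\le\Re(1/w)\le2$ there. So in \eqref{BR} we may deform $\mathcal C$ to $\gamma_L\cup\gamma_0$.

A graph over the imaginary axis does not meet its horizontal translates. Deforming through such graphs with fixed endpoints therefore gives
\[
\det(I+\cK)_{\gamma_0}=\det(I+\cK)_{\gamma_R}.
\]
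By Lemma \ref{kernel} this determinant is bounded away from zero for large $t$. For $w'\in\gamma_L$, let $\phi=\phi_{w'}$ be the unique solution on $\gamma_0$ of
\begin{equation}\label{phi}
\phi(w)=\cK(w,w')-\int_{\gamma_0}\cK(w,z)\phi(z)\,\frac{\dd z}{2\pi i}.
\end{equation}
The right side extends $\phi$ analytically to $\{\Re w\ge0\}\setminus\{0\}$. The Schur complement formula gives
\begin{equation}\label{schur}
\Ex e^{uY}=\det(I+\cK)_{\gamma_R}\,\det(I+\Sigma)_{\gamma_L},\qquad\Sigma(w,w'):=\phi_{w'}(w).
\end{equation}

\noindent\textbf{Step 2: the crossed poles.} For $j\in\{0,R\}$ let
\[
F_j(z):=\frac1{z-w'}-\int_{\gamma_j}\frac{\phi(\zeta)}{z-\zeta}\,\frac{\dd\zeta}{2\pi i}.
\]
By \eqref{series} and \eqref{phi}, $\phi(w)=\sum_{n\ge1}u^nG(w)G(w+n)^{-1}F_0(w+n)$. Separating the first term yields the recursion
\begin{equation}\label{rec}
\phi(w)=\frac{uG(w)}{G(w+1)}\big(F_0(w+1)+\phi(w+1)\big).
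\end{equation}
Cauchy's formula shows that
\begin{equation}\label{jump}
F_0+\phi=F_R\ \text{ between $\gamma_0$ and $\gamma_R$},\qquad F_0=F_R\ \text{ to the right of }\gamma_R .
\end{equation}
The first identity sums the contributions of all the crossed poles. The second shows that for $w\in\Lambda$, equation \eqref{phi} remains true with $\gamma_0$ replaced by $\gamma_R$.

By Lemma \ref{kernel}, Hadamard's inequality and the lower bound on the determinant, the Fredholm resolvent kernel on $\gamma_R$ is bounded by $C\eta^{-1}e^{-c|W|^2}$. Hence $|\phi(w)|\le C\eta^{-1}e^{-c|W|^2}$ on $\gamma_R$. Inserting this into the equation on $\Lambda$ gives $|\phi|\le C/\eta$ on all of $\Lambda$. For $w\in\gamma_L$ with $w+1\notin\gamma_R$, either case of \eqref{jump} now gives
\[
|F_0(w+1)+\phi(w+1)|\le\frac C\eta\log\Big(2+\frac\theta{\dist(w+1,\gamma_R)}\Big).
\]
The integral of the logarithm over $\gamma_L$ is at most $C\theta$, since $1+\gamma_L$ crosses $\gamma_R$ at a fixed nonzero angle.

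\smallskip
\noindent\textbf{Step 3: conclusion.} We have $A=(1+o(1))t/(2\theta^2)$. So for $w=iy\in\gamma_L$, where $|y|\le2\theta/3$,
\[
\Big|\frac{uG(w)}{G(w+1)}\Big|=\frac{e^{A-t/(2y^2)}}{|y|}\le\frac{e^{-t/(4y^2)}}{|y|}\le Ce^{-T\theta^2/8}.
\]
By \eqref{rec},
\[
\int_{\gamma_L}\sup_{w'}|\Sigma(w,w')|\,|\dd w|\le C\theta\,T^{1/3}e^{-T\theta^2/8}\to0 .
\]
Hadamard's inequality gives $\det(I+\Sigma)_{\gamma_L}\to1$. With $\tilde\chi:=\eta(\log Y+tJ(v)+\psi(\theta))$, formula \eqref{schur} and Lemma \ref{kernel} now say that
\[
\Ex\exp\big(-e^{(\tilde\chi-r)/\eta}\big)\to\Pr(\chi\le r)\qquad\text{for every }r .
\]
Since $\eta\to0$ and the law of $\chi$ is continuous, $\tilde\chi\stackrel d\to\chi$. Finally, $\psi(\theta)=\log(t/x)+o(1)$ and $T\sim x^4/t^3$.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{max}}\label{sec6}

Put $\la=x/t$. All test functions below are smooth and constant near $\pm\infty$.

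\begin{proof}[Proof of Theorem \ref{main}(a)]
By Proposition \ref{unif} we may assume $m<\infty$. The centerings in $\cN^\nu$ and $\cN^\fu$ agree. Apply Theorem \ref{comp} with $\nu'=\fu$ to a fixed test function of $(\la^4t)^{-1/3}\cN$. The two expectations differ by at most
\[
C(\la^4t)^{-1/3}\big(\la^{3m+4}t+\la^{m+2}\log t\big)+C/t=C(\la^{9m+8}t^2)^{1/3}+o(1).
\]
This tends to zero, and Proposition \ref{unif} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Here $S=\la^{3m+4}t\gg(\la^4t)^{1/3}$, so $\cN^\fu/S\to0$ in probability. Theorem \ref{comp}, applied to a fixed test function of $\gamma\cN/S$, gives $\limsup_t\Pr(|\cN^\nu|>S/\gamma)\le C\gamma$. It remains to prove the lower bound.

By \eqref{scaling} we may assume that $t$ is an integer and $\sigma=1+O(1/t)$. Fix $\gamma\in(0,1)$ and put
\[
\epsilon=\iota\gamma\la^{3m},\qquad\nu'=(1+\epsilon)\fu,\qquad\cN':=\cN^\nu+\log Y^{\nu'}-\log Y^\nu,
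\]
where the last expression means $\log Y^{\nu'}$ with the centering that belongs to $\nu$. By \eqref{Jexp},
\[
\partial_\sigma\big[\sigma^{-2}J(\sigma\la)\big]=\sigma\la^4/12+O(\la^6).
\]
The parameter of $\nu'$ is $\sigma/(1+\epsilon)$. Hence Proposition \ref{unif} gives
\begin{equation}\label{shift}
\cN'/(\gamma S)\to\iota/12\quad\text{in probability}.
\end{equation}

Let $f_0$ be a nondecreasing test function that equals $0$ to the left and $1$ to the right of the interval between $\iota/14$ and $\iota/13$. Let $f$ be defined by $f(\log Y^\nu)=f_0(\cN^\nu/(\gamma S))$. In the notation of Section \ref{sec4}, $N_1\le C/(\gamma S)$ and $N_2\le C/(\gamma S)^2$ for large $t$. Put $\kappa=\int q^m\dd(\fu-\nu)$ and $D=d/y_*$. Write $\nu'-\nu=(\fu-\nu)+\epsilon\fu$. Use \eqref{taylor} with $i=m$ for the first part and with $i=0$ for the second. By \eqref{gder},
\begin{align*}
\int\Delta_g\,\dd(\nu'-\nu)&=f'(L(y))\Big[\frac\kappa{k!}L^{(k)}(y)d^k+\frac\epsilon{4\sigma}L''(y)d^2\Big]\\
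&\quad+O\Big(N_2\big(D^k+|\epsilon|D^2\big)+(N_1+N_2)\big(D^{k+1}+|\epsilon|D^3\big)\Big).
\end{align*}
By \eqref{Lder}, $\kappa L^{(k)}$ has sign $\iota$ and $\epsilon L''$ has sign $-\iota$. Therefore $-\iota$ times the square bracket is at most
\[
-c(d/\bar y)^{m+2}+C|\epsilon|(d/\bar y)^2\le C|\epsilon|^{1+1/m}D,
\]
by Young's inequality. Since $f'\ge0$, we may apply Proposition \ref{onesided}, exchanging $\nu$ and $\nu'$ if $\iota=1$. The term with $j=1$ contributes
\[
CN_1|\epsilon|^{1+1/m}(\la t+\la\log t)\le C\gamma^{1/m}.
\]
The other terms contribute $O(N_2S)+O((N_1+N_2)(\la^3S+1))+O(1/t)$, which tends to zero. Thus
\[
\limsup_{t\to\infty}\ \iota\Big(\Ex f_0\big(\cN'/(\gamma S)\big)-\Ex f_0\big(\cN^\nu/(\gamma S)\big)\Big)\le C\gamma^{1/m},
\]
with $C$ independent of $\gamma$. By \eqref{shift}, the first expectation tends to $1$ if $\iota=1$ and to $0$ if $\iota=-1$. In both cases
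\[
\limsup_{t\to\infty}\Pr(\iota\,\cN^\nu\le\gamma S/14)\le C\gamma^{1/m},
\]
and we let $\gamma\downarrow0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{max}]
The hypothesis says that $t^{3/4}\ll x_*\ll t^{\beta(\nu)}$. Fix $r\in\R$ and let $x=x_*+r(\sigma^2x_*/2)^{1/3}$. By \eqref{Jexp}, the centering in $\cN^\nu$ has derivative $(1+o(1))x_*/t$ between $x_*$ and $x$. Theorem \ref{main}(a) gives
\[
\Big(\frac{\sigma^2x_*^4}{2t^3}\Big)^{-1/3}\log\big(NY^\nu(t,x)\big)\stackrel d\to\chi-r .
\]
Given the flow, the particles are independent. Since $x_*^4/t^3\to\infty$,
\[
\Pr\Big(\max_{i\le N}X_t^i<x\Big)=\Ex\big[(1-Y^\nu(t,x))^N\big]\to\Pr(\chi\le r).\qedhere
\]
\end{proof}

\end{document}
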